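\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf A}
\renewcommand{\P}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Gm}{\mathbf G_{\mathrm m}}
\newcommand{\sA}{\mathscr A}
\newcommand{\sC}{\mathscr C}
\newcommand{\sD}{\mathscr D}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sH}{\mathscr H}
\newcommand{\sI}{\mathscr I}
\newcommand{\sJ}{\mathscr J}
\newcommand{\sL}{\mathscr L}
\newcommand{\sO}{\mathscr O}
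\newcommand{\sV}{\mathscr V}
\newcommand{\sW}{\mathscr W}
\newcommand{\sY}{\mathscr Y}
\newcommand{\sZ}{\mathscr Z}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title{Zero-cycles on rational surfaces and towers of conics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $2$-primary part of the local-global conjecture of Colliot-Th\'el\`ene and Sansuc on zero-cycles of degree~$0$, for every geometrically rational surface over every number field. The result is unconditional and covers all del Pezzo surfaces of degree~$1$ and~$2$. The proof shows that after odd integers are inverted, these zero-cycles are parametrised by iterated fibrations into Weil restrictions of conics, to which the fibration method applies.
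\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, projective, geometrically rational surface over a number field~$k$, and let $A_0(X)$ be its Chow group of zero-cycles of degree~$0$. By the work of Bloch~\cite{bloch}, Colliot-Th\'el\`ene and Sansuc~\cite{cts} and Colliot-Th\'el\`ene~\cite{ct83}, the groups $A_0(X)$ and $A_0(X_{k_v})$ are finite, and $A_0(X_{k_v})=0$ for almost all places~$v$. The Brauer--Manin pairing and the global reciprocity law give a complex
\begin{equation}\label{eq:complex}
A_0(X)\longrightarrow \bigoplus_v A_0(X_{k_v})\longrightarrow \Hom(\Br(X),\Q/\Z).
\end{equation}
In 1981, Colliot-Th\'el\`ene and Sansuc predicted that reciprocity is the only constraint on the local classes of a global cycle.

\begin{conj}[{\cite[\S4]{cts}}]\label{conj}
The complex~\eqref{eq:complex} is exact.
\end{conj}

For conic bundles over $\P^1_k$, this was proved by Salberger~\cite{salberger}. His method was extended in~\cite{ctsd}, \cite{ctssd} and~\cite{ctreglees}, and Harpaz and Wittenberg~\cite{hw} eventually obtained a fibration theorem for zero-cycles that allows arbitrary rationally connected fibres. These results require a fibration with rationally connected fibres, and a del Pezzo surface of Picard rank~$1$ and degree at most~$3$ has none, even birationally. Over global function fields, Tian~\cite{tian} established the local-global principle for all geometrically rational surfaces by studying curves on threefolds over finite fields. Over number fields, we know of no general unconditional result in the literature for del Pezzo surfaces of degree~$1$ or~$2$.

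We settle the $2$-primary part of the conjecture.

\begin{thm}\label{th:surfaces}
Let $X$ be a smooth, projective, geometrically rational surface over a number field. The complex~\eqref{eq:complex} becomes exact after tensoring with~$\Z_{(2)}$. Equivalently, its homology has odd order.
\end{thm}

There is no hypothesis on the Galois action on $\Pic(X_{\bar k})$, on the bad reduction of~$X$, or on the existence of a zero-cycle of degree~$1$. Neither Schinzel's hypothesis nor the finiteness of Tate--Shafarevich groups is used. We do not prove the odd part of Conjecture~\ref{conj}. That part is empty when the local groups have no odd torsion, so the full conjecture follows in that case. For instance, it holds for all the surfaces $w^2=ax^4+by^4+cz^4$ (Corollary~\ref{cor:full}).

Once $X$ has a zero-cycle of odd degree, the argument needs only one property of rational surfaces, which they possess by \cite[Theorem~A]{ct83}:
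\begin{equation}\tag{$*$}
A_0(X_F)\otimes\Z_{(2)}=0\quad\text{for every field extension $F/k$ with $\operatorname{cd}(F)\leq1$.}
\end{equation}
It therefore applies in any dimension.

\begin{thm}\label{th:general}
Let $X$ be a smooth, projective, rationally connected variety over a number field, with a zero-cycle of odd degree. If $X$ satisfies~$(*)$, the complex~\eqref{eq:complex} becomes exact after tensoring with~$\Z_{(2)}$.
\end{thm}

We apply the fibration method to an auxiliary variety. Call \emph{tower} an iterated fibration into Weil restrictions of conics. In the situation of Theorem~\ref{th:general}, we construct a tower~$Y$ and correspondences from $X$ to~$Y$ and from $Y$ to~$X$ whose composite acts on $A_0$ as an odd integer. To this end, we call a class \emph{accessible} if it can be joined to~$0$ in a family of zero-cycles parametrised by a tower. The central result of the article (Theorem~\ref{th:descent}) says that a class which becomes accessible over the function field of a conic is already accessible. Iterating this, we may test accessibility over a field of cohomological dimension at most~$1$, where $(*)$ applies.

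Accessible classes are introduced in~\S\ref{sec:towers}, where we also show how a Weil restriction turns a tower over a function field into a tower over the ground field. In~\S\ref{sec:lifting}, we lift accessibility along conic bundles. The conic bundles that we need come from parameter spaces of modules over quaternion algebras, built in~\S\ref{sec:twisted}. The descent theorem is proved in~\S\ref{sec:descent}. Number fields only enter in~\S\ref{sec:applications}.

Several of the tools have a history. The use of linear systems on the base of a conic bundle goes back to~\cite{salberger} and~\cite{ctreglees}. Killing obstructions by elementary transformations, for modules over Azumaya algebras on a surface, is a technique of de~Jong~\cite{dejong} and Lieblich~\cite{lieblich}. Enlarging cycles so as to turn an equivalence into a deformation is a theme of Koll\'ar and Tian~\cite{kt}. The passage to a field of small cohomological dimension through function fields of quadrics is due to Merkurjev~\cite{merkurjev91}.

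\bigskip
\emph{Notation and conventions.}
All fields have characteristic~$0$. Varieties are quasi-projective and need not be connected. Conics are smooth. We write $R_{E/F}$ for Weil restriction and set $\CH(X)=\CH_0(X)\otimes\Z_{(2)}$.

A field is \emph{$2$-special} if its absolute Galois group is a pro-$2$-group. Every field has a \emph{$2$-special closure}, which is a filtered union of extensions of odd degree. A $2$-special field~$L$ is large (see~\cite{ctlarge}). Hence, by Koll\'ar's theorem \cite[Theorem~1.4]{kollar}, every $L$-point of a smooth, projective, rationally connected variety lies on a very free rational curve defined over~$L$, and its $R$-equivalence class is Zariski dense.

By \emph{Bertini's theorem} we mean the following statement (cf.~\cite{ak}). Let $V$ be smooth and projective of pure dimension~$n$, let $D\subset V$ be a closed subscheme and let $\sL$ be a line bundle. Suppose given a space of sections that generates $\sI_D\otimes\sL$. If $D$ is finite with tangent spaces of dimension at most~$1$ (resp.\ is a nodal curve), then $n-1$ (resp.\ $n-2$) general sections in this space cut out a smooth curve (resp.\ surface) containing~$D$. Outside~$D$, it meets any given subvariety properly. Indeed, outside~$D$ this is the usual theorem, and along~$D$ the differentials of general sections are independent by a dimension count. Over an affine base, we apply this to finitely many closed fibres and lift the sections. The result is smooth over a neighbourhood of the chosen points.

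\section{Towers and accessible classes}\label{sec:towers}

In this section, $X$ is a smooth projective variety over a field~$L$.

\subsection{Families of zero-cycles}\label{subsec:families}

Let $Z$ be a smooth integral variety over~$L$. A \emph{family} on~$Z$, with values in~$X$, is an element $\Gamma\in\CH(X_{L(Z)})$. For any extension $F/L$ and any $v\in Z(F)$, one obtains a class $\Gamma(v)\in\CH(X_F)$ by extending $\Gamma$ to a cycle on $Z\times X$ and pulling back. We shall use the following standard facts, which also hold with integral coefficients (see \cite[Appendix~RC]{km} and \cite{fulton}).

\begin{itemize}
\item The class $\Gamma(v)$ does not depend on the extension of~$\Gamma$. Its formation commutes with extending~$F$, with pull-back along morphisms of smooth varieties, with specialisation along arcs $\Spec F[[t]]\to Z$, and with norms along finite \'etale covers.
\item By taking norms, one defines $\Gamma(y)$ for any zero-cycle~$y$ on~$Z_F$. If $Z$ is projective, this gives a map $\CH(Z_F)\to\CH(X_F)$, and we call $\Gamma$ a \emph{correspondence}. Correspondences commute with the evaluation of families.
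\item If $Z'\to Z$ is dominant and $L(Z')/L(Z)$ is purely transcendental, every family on~$Z'$ comes from a unique family on~$Z$. In particular, families on rational varieties are constant.
\end{itemize}
A rational map $Z\dashrightarrow X$ defines a family, for which we use the same letter.

\subsection{Accessible classes}

\begin{defn}
A \emph{tower} of length~$n$ over~$L$ is a smooth, geometrically integral variety~$Z$ for which there exist fields $L=K_0\subset\dots\subset K_n=L(Z)$ such that each $K_{j+1}$ is the function field of $R_{E_j/K_j}Q_j$, for a finite \'etale $K_j$-algebra $E_j$ and a conic $Q_j$ over~$E_j$.

A class $z\in\CH(X)$ is \emph{accessible} if $z=\Gamma(v_1)-\Gamma(v_0)$ for some tower~$Z$ over~$L$, some family $\Gamma$ on~$Z$ and some $v_0,v_1\in Z(L)$.
\end{defn}

We can always take $Z$ projective and $\Gamma(v_0)=0$. Projective towers are rationally connected, by~\cite{ghs}. Smooth rational varieties are towers. So is a smooth variety fibred over a tower, if the generic fibre is a tower.

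Let $K/K_0$ be a finite extension of fields containing~$L$ and let $Z$ be a tower over~$K$. Applying $R_{K/K_0}$ to each stage shows that $R_{K/K_0}Z$ is a tower over~$K_0$. A family $\Gamma$ on~$Z$ induces a family $N\Gamma$ on $R_{K/K_0}Z$, whose value at $w\in(R_{K/K_0}Z)(F)=Z(K\otimes_{K_0}F)$ is the norm of $\Gamma(w)$ from $K\otimes_{K_0}F$ to~$F$.

\begin{lem}\label{lem:formal}
Accessible classes form a $\Z_{(2)}$-submodule of $\CH(X)$. They are preserved by correspondences, by extension of scalars and by norms. A class that becomes accessible over a filtered union of extensions of~$L$ does so over one of them. A class that becomes accessible over a $2$-special closure of~$L$ is accessible.
\end{lem}

\begin{proof}
Use products of towers for sums, and $N\Gamma$ for norms. The assertion on filtered unions holds because the definition involves finitely many data. The last assertion follows by taking the norm from an extension of odd degree.
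\end{proof}

The next lemma replaces a tower over a function field with a tower over~$L$.

\begin{lem}\label{lem:weil}
Let $K/L$ be a finitely generated extension and let $z\in\CH(X_K)$ be accessible. There exist a projective tower $Y$ over~$L$, a family $\Gamma$ on~$Y$, and points $w_0\in Y(L)$ and $w\in Y(K)$, such that $\Gamma(w_0)=0$ and $\Gamma(w)=z$.
\end{lem}

\begin{proof}
Choose a tower $Z$ over~$K$, a family $\Delta$ on~$Z$ and $v_0,v_1\in Z(K)$ with $\Delta(v_0)=0$ and $\Delta(v_1)=z$. Write $K$ as a finite extension of $K_0=L(t_1,\dots,t_d)$. Spread $R_{K/K_0}Z$ out over an open subset of $\A^d_L$ and let $Y$ be a smooth compactification of the total space. This is a tower over~$L$. Set $\Gamma=N\Delta$.

The point $v_0$ gives a $K_0$-point of~$Y$ at which $\Gamma$ vanishes. Specialising the~$t_i$ yields~$w_0$. Write $K\otimes_{K_0}K=K\times K'$, the first projection being multiplication. The pair $(v_1,v_0)\in Z(K)\times Z(K')$ is a $K$-point $w$ of $R_{K/K_0}Z$, and $\Gamma(w)=z+0$.
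\end{proof}

\subsection{Configurations}

A \emph{configuration} on~$X$ over an $L$-scheme~$S$ is a finite \'etale $S$-scheme equipped with an $L$-morphism to~$X$. A configuration over a field~$F$ has a class in $\CH_0(X_F)$.

\begin{lem}\label{lem:config}
Let $y,y'$ be configurations over~$F$ with the same class in $\CH_0(X_F)$. There exist a configuration $R$ over~$F$ and a configuration $Y$ over an open neighbourhood of $\{0,1\}$ in~$\A^1_F$ such that $Y_0\simeq y\sqcup R$ and $Y_1\simeq y'\sqcup R$.
\end{lem}

\begin{proof}
Write $y\approx y'$ if such $R$ and $Y$ exist. This relation is reflexive, symmetric, cancellative and compatible with disjoint unions. It is transitive: if $(R,Y)$ relates $y$ to~$y'$ and $(R',Y')$ relates $y'$ to~$y''$, then $(R\sqcup y'\sqcup R',Y\sqcup Y')$ relates $y$ to~$y''$. It is therefore equality in a quotient~$G$ of the Grothendieck group of configurations.

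Let $x\in X(E)$ and let $E'/E$ be an extension of degree~$n$. Interpolating linearly between two monic separable polynomials of degree~$n$ over~$E$ shows that $\Spec E'$ equals $n\Spec E$ in~$G$. Hence $G$ is a quotient of the group of zero-cycles on~$X_F$.

Let $B$ be a smooth projective curve over~$F$ mapping to~$X$. If a rational function on~$B$ has only simple zeros and poles, its divisor clearly vanishes in~$G$. For any closed point~$b$, there is such a function that vanishes at~$b$ and whose other zeros and poles avoid a given finite set. The divisors of these functions therefore generate all principal divisors on~$B$. Thus rationally trivial cycles vanish in~$G$.
\end{proof}

\section{Lifting along conic bundles}\label{sec:lifting}

\begin{prop}\label{prop:lifting}
Let $L$ be a $2$-special field and let $\pi:P\to M$ be a morphism of smooth projective varieties over~$L$. Assume that $\pi$ is a smooth conic bundle over a dense open subset $M^0$, and that $\pi^{-1}(M^0)$ is dense. If $y\in\CH(P)$ and $\pi_*y$ is accessible, then $y$ is accessible.
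\end{prop}

\begin{proof}
We may assume that $M$ is connected. After multiplying by an odd integer and moving the cycle, we can write $y=y_1-y_0$, where $y_0,y_1$ are configurations on $\pi^{-1}(M^0)$, and find a projective tower~$Z$, a family $\Gamma$ with integral coefficients and $v_0,v_1\in Z(L)$ such that $\Gamma(v_i)=\pi_*y_i$ in $\CH_0(M)$. Write $\Gamma=\Gamma^+-\Gamma^-$ for configurations $\Gamma^\pm$ over a dense open subset of~$Z$. By Koll\'ar's theorem, we may assume that this subset contains $v_0$ and~$v_1$.

Lemma~\ref{lem:config} provides configurations $Y^{i}$ on~$M$, for $i\in\{0,1\}$, with
\[
Y^i_0\simeq\Gamma^+_{v_i}\sqcup R_i,\qquad Y^i_1\simeq\Gamma^-_{v_i}\sqcup y_i\sqcup R_i.
\]
Let $t_0,t_1$ be the coordinates of~$\A^2$. Over an open subset of $Z\times\A^2$, set
\[
G^+=\Gamma^+\sqcup Y^0_{t_0}\sqcup Y^1_{t_1},\qquad G^-=\Gamma^-\sqcup Y^0_0\sqcup Y^1_0.
\]
At the points $u_0=(v_0,1,0)$ and $u_1=(v_1,0,1)$, we have isomorphisms of configurations
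\begin{equation}\label{eq:cancel}
G^+_{u_i}\simeq G^-_{u_i}\sqcup y_i.
\end{equation}
Blow up $u_0$ and~$u_1$, and let $O$ be the semilocal Dedekind ring at the generic points of the two exceptional divisors. Glue $G^-_O$ to $G^+_O$ along the closed fibres of $G^-_O$, using~\eqref{eq:cancel}. We obtain a finite $O$-scheme $G$ with a morphism to~$M$. Its fibres have tangent spaces of dimension at most~$1$. Embed $G$ in $M\times\P^N_O$. By Bertini's theorem, it lies on a smooth projective relative curve $B\subset M\times\P^N_O$ such that the inverse image $B^0$ of~$M^0$ is dense in each fibre.

There is a relative divisor $H\subset B^0\setminus G$, finite \'etale over~$O$ and of arbitrarily large degree on each component of the fibres, such that $H\to M$ lifts to~$P$. Indeed, near the generic points of the closed fibres of~$B$, the conic bundle acquires a section after extracting the square root of a unit. This double cover extends to a finite flat double cover $B'\to B$. A general sufficiently ample divisor on~$B'$ maps isomorphically onto a divisor $H$ as required.

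Take $H$ so large that $\sO_B(G^+-G^-+H)$ has no $H^1$ on the fibres. Its sections form a vector bundle over~$O$. Let $V$ be the open subset of sections whose zero scheme $D$ is finite \'etale and contained in~$B^0$, and set
\[
Z'=R_{D/V}(D\times_MP).
\]
This scheme is smooth over~$O$, and it spreads out to a tower over~$L$. The tautological lift of~$D$ minus the chosen lift of~$H$ is a family on this tower, with values in~$P$. By~\eqref{eq:cancel}, the divisor $G^+-G^-+H$ restricts to $y_i+H$ on the $i$th closed fibre. With its given lift to~$P$, it defines a rational section of~$Z'$ over the $i$th exceptional divisor. That divisor is a projective space, so we obtain an $L$-point at which the family takes the value~$y_i$. Hence $y_1-y_0$ is accessible.
\end{proof}

\section{Twisted sheaves on surfaces}\label{sec:twisted}

\subsection{Twisted classes}

Let $X$ be a smooth projective variety and $T$ a smooth variety over a field~$L$. We fix a smooth projective morphism $\sW\to T$ of pure relative dimension~$2$, a morphism $\sW\to X$ and a class $\omega\in K_0(\sW)$.

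Let $S$ be a $T$-scheme which is a smooth variety over some extension of~$L$. A \emph{twisted class} over~$S$ is a pair $(\sA,\kappa)$, where $\sA$ is an Azumaya algebra of degree~$2$ on~$S$ and $\kappa$ lies in the Grothendieck group of coherent $\sA$-modules on~$\sW_S$. We require that at every geometric point of~$S$, the class corresponding to~$\kappa$ under Morita equivalence have the same rank and determinant as~$\omega$. It is enough to check this above the generic points of~$S$.

Suppose that $S=\Spec F$ and that $\sA$ is split. Then $\kappa-\omega\in K_0(\sW_F)$ has trivial rank and determinant, so it is the class of a unique element of $\CH_0(\sW_F)$, namely $-c_2(\kappa-\omega)$. We denote the image of this element by
\[
r(\sA,\kappa)\in\CH(X_F).
\]
For general~$S$, the classes $r$ obtained in this way are the values of a single family on the conic bundle associated with~$\sA$.

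If $\sC\to S$ is a smooth conic bundle, we let $\sH$ denote the canonical non-split extension of $T_{\sC/S}$ by~$\sO_\sC$. It is a module over the algebra associated with~$\sC$. On a split fibre, it corresponds to $\sO(1)$ under Morita equivalence.

\subsection{A common parameter space}

\begin{prop}\label{prop:moduli}
Suppose given twisted classes over finitely many smooth integral $L$-varieties $S_j\to T$, and finitely many marked points $s\in S_j(F)$, where $j$ and the extension $F/L$ may depend on~$s$. There exist a smooth $L$-variety $M\to T$ carrying a twisted class, a smooth compactification $\overline M$, rational maps $\psi_j:S_j\dashrightarrow M$ over~$T$ and points $m_s\in M(F)$ with the following properties.
\begin{enumerate}
\item At the generic point of~$S_j$, the twisted class of~$M$ pulls back to the given one.
\item The points $s$ and $m_s$ have the same image in~$T$ and carry isomorphic twisted classes. Moreover $\psi_j(s)=[m_s]$ in $\CH(\overline M_F)$.
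\item If two marked $F$-points $s,s'$ have the same image in~$T$ and carry isomorphic twisted classes, then $[m_s]=[m_{s'}]$ in $\CH(\overline M_F)$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that the $S_j$ are affine. Fix a projective embedding of~$\sW$ over~$T$. Call a module \emph{standard} if it is a direct sum of modules $\sA\otimes\sO(n)$.

\step{Step 1. From classes to modules.}
Coherent modules have finite locally free resolutions, and every locally free module is a quotient of a standard one. Hence there is a sum $\sV$ of line bundles $\sO(n)$, independent of~$j$, such that
\[
\kappa_j=[\sE_j]-[\sA_j\otimes\sV]
\]
with $\sE_j$ locally free. We are free to enlarge~$\sV$, and we assume that the $\sE_j$ have rank at least~$3$ after Morita equivalence.

Let $s,s'$ be as in~(3) and let $\sE,\sE'$ be the corresponding modules on~$\sW_F$. They have the same class. By Heller's criterion~\cite{heller}, there are locally free modules $\sF',\sF'',\sG$ such that $\sE\oplus\sG$ and $\sE'\oplus\sG$ are both extensions of $\sF''$ by~$\sF'$. Choose an exact sequence $0\to\sG'\to\sF\to\sG\to0$ with $\sF$ standard. Any extension is joined to the split one by a family over~$\A^1_F$. Consecutive terms of the list
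\[
\sE\oplus\sF,\quad \sE\oplus\sG\oplus\sG',\quad \sF'\oplus\sF''\oplus\sG',\quad \sE'\oplus\sG\oplus\sG',\quad \sE'\oplus\sF
\]
are therefore the fibres at $0$ and~$1$ of a locally free module on $\sW_F\times\A^1$. After enlarging~$\sV$, we may thus assume that $\sE$ and $\sE'$ are themselves joined by a chain of such modules, for all pairs $s,s'$ as in~(3). We add these affine lines to our list of bases, with $0$ and~$1$ as marked points.

\step{Step 2. Framings.}
We write $\Ext^2_0$ for the kernel of the trace map from $\Ext^2$ to $H^2(\sO)$. Given integers $d,m,n$, a \emph{framing} of a fibre $(\sA,\sE)$ consists of the following successive choices:
\begin{itemize}
\item invertible pure quaternions $i,j\in\sA$ with $ij=-ji$;
\item two forms of degree~$d$ that cut out a finite \'etale subscheme $\Sigma$ of the surface;
\item a surjection $\sE\to\sA\otimes\sO_\Sigma$ whose kernel $\sE^\flat$ satisfies $\Ext^2_0(\sE^\flat,\sE^\flat)=0$ and $H^q(\sE^\flat(m))=0$ for $q>0$;
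\item a surjection $(\sA\otimes\sO(-m))^n\to\sE^\flat$.
\end{itemize}
For each base~$S$, framings are parametrised by a scheme $S^\sharp\to S$, obtained by repeatedly passing to an open subset of a vector bundle.

We claim that $d,m,n$ can be chosen so that every marked point lifts to~$S^\sharp$. As our fields are infinite, it suffices to lift geometric points. Once the vanishing of $\Ext^2_0$ is achieved, the other conditions hold for large $m$ and~$n$. By Morita equivalence, we are given a vector bundle $E$ of rank at least~$3$ on a surface~$W$, and we must choose a quotient of rank~$2$ of its fibre at each point of~$\Sigma$. By Serre duality, $\Ext^2_0(E^\flat,E^\flat)$ is dual to the space of traceless maps $E\to E\otimes\Omega^2_W$ that preserve the kernels of these quotients. Let $h$ be the dimension of the space of all traceless maps. For $d$ large, we can choose $\Sigma$ to contain $h$ disjoint subsets, on none of which a nonzero traceless map vanishes identically. A nonzero traceless matrix does not preserve a general subspace of codimension~$2$. Each of the $h$ subsets can therefore be used to lower the dimension, until it reaches~$0$. This proves the claim.

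\step{Step 3. The variety $M$.}
Over $T\times\Gm^2$, consider the quaternion algebra $\sA=(a,b)$, where $a,b$ are the coordinates of~$\Gm^2$, and the relative Quot scheme of $\sA$-module quotients $\sF$ of $(\sA\otimes\sO(-m))^n$. We only retain the finitely many Hilbert polynomials that occur in Step~2. Set
\[
\kappa=[\sF]+[\sA]\cdot(1-[\sO(-d)])^2-[\sA\otimes\sV].
\]
Requiring $\kappa$ to have the rank and determinant of~$\omega$ defines a closed subscheme, by means of the relative Picard scheme. Let $M$ be its open subset on which $\sF$ is torsion-free, $H^1(\sF(m))=0$ and $\Ext^2_0(\sF,\sF)=0$.

The scheme $M$ is smooth over $T\times\Gm^2$. To see this, we may split $\sA$ by an \'etale cover. By the theorem of Mukai and Artamkin (see~\cite{mukai}, \cite{artamkin}, \cite[\S4.5]{hl}), the obstruction to deforming a torsion-free sheaf, given deformations of the surface and of the determinant, lies in~$\Ext^2_0$. The surjection then deforms as well, since $H^1(\sF(m))=0$.

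Sending a framing to $(i^2,j^2,\sE^\flat)$ defines a morphism $S^\sharp\to M$ which respects twisted classes. Let $\psi_j$ be its composite with a rational section of $S_j^\sharp\to S_j$, and let $m_s$ be the image of a framing of~$s$. By~\S\ref{subsec:families}, the family defined by $S^\sharp\to\overline M$ comes from a family on~$S$. This gives (1) and~(2). On the affine lines added in Step~1, this family is constant. Isomorphic modules admit framings with the same image in~$M$, so (3) follows.
\end{proof}

In the situation of Proposition~\ref{prop:moduli}, we let $\pi:P\to\overline M$ denote a smooth compactification of the conic bundle over~$M$ associated with its algebra. Then $r$ is a correspondence from $P$ to~$X$.

\section{Descent along a conic}\label{sec:descent}

The goal of this section is the following theorem.

\begin{thm}\label{th:descent}
Let $X$ be a smooth projective variety and $C$ a conic over a field~$L$. A class $z\in\CH(X)$ that becomes accessible over $L(C)$ is accessible.
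\end{thm}

By Lemma~\ref{lem:formal}, we may assume that $L$ is $2$-special. We do so until the proof is complete.

\subsection{Classes killed by a conic}

\begin{prop}\label{prop:killed}
If $z\in\CH(X)$ vanishes over $F=L(C)$, then $z$ is accessible.
\end{prop}

\begin{proof}
View $C$ as a curve in~$\P^2_L$. The proof has four steps.

\step{Step 1. Reduction to two maps that agree on~$C$.}
After multiplying by an odd integer, write $z=z^+-z^-$, where $z^\pm$ are configurations over~$L$ with the same class in $\CH_0(X_F)$. Lemma~\ref{lem:config} gives a configuration $Y$ over an open subset $U\subset\A^1_F$ with $Y_0\simeq z^+\sqcup R$ and $Y_1\simeq z^-\sqcup R$.

Write $F$ as a quadratic extension of $L(t)$, with involution~$\sigma$, and set $Q=R_{F/L(t)}U$. Pulling $Y$ back along $Q_F\to U$ and composing with $Q_F\to Q$, we obtain a configuration $NY$ over~$Q$. Define $NY_0$ in the same way from the constant configuration~$Y_0$. The difference of
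\[
G_1=z^+\sqcup NY\quad\text{and}\quad G_2=z^-\sqcup NY_0
\]
has constant class~$z$. At the point $q=(1,0)$ of $Q(F)=U(F\otimes_{L(t)}F)$, both configurations are isomorphic to $z^+\sqcup z^-\sqcup R\sqcup Y_0^\sigma$.

Spread $Q$ out to an open subset of~$\A^3_L$, and lift the three coordinates of~$q$ to the local ring of $\P^2_L$ at the generic point of~$C$. We obtain two configurations over this ring, with isomorphic closed fibres. Lifting a primitive element of the closed fibre embeds both of them in $X\times\P^1$. Let $X'$ be a smooth compactification of the variety of \'etale subschemes of $X\times\P^1$ of the relevant degree. We have constructed rational maps $f_1,f_2:\P^2\dashrightarrow X'$ that are defined, and agree, at the generic point of~$C$. They define constant families $z_1,z_2\in\CH(X')$, and the tautological correspondence sends $z_1-z_2$ to~$z$.

Replacing $X$ with a connected component of~$X'$, we may assume that $f_1,f_2$ take values in~$X$ and that $z=z_1-z_2$.

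\step{Step 2. A family of surfaces.}
Choose a conic $C'\subset\P^2_L$ that has a rational point and avoids the points of indeterminacy of $f_1$ and~$f_2$. Consider the pencil whose members at $s=0$ and $s=1$ are $C$ and~$C'$. Apply semistable reduction at $s=0$, after a base change $s\mapsto s^e$. We obtain a neighbourhood $B$ of $\{0,1\}$ in~$\A^1_L$, a smooth conic bundle $\sC\to B$, and a projective birational morphism $\sZ\to\sC$ from a smooth surface on which $f_1$ and~$f_2$ are morphisms. It is an isomorphism over $B\setminus\{0\}$. The fibre $\sZ_0$ is a nodal curve. One of its components is~$C$ and the others are contracted in~$\sC$.

Let $T$ be the blow-up of $B\times B$ at $(0,0)$, with projections $s_1,s_2$. Let $T_0$ be the exceptional curve, and let $T_1,T_2$ be the strict transforms of $B\times\{0\}$ and $\{0\}\times B$. Mark the four points
\[
x_1=T_0\cap T_1,\quad x_2=T_0\cap T_2,\quad y_1=(1,0)\in T_1,\quad y_2=(0,1)\in T_2.
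\]
We shall freely replace $T$ with an affine neighbourhood of these points.

Let $\sZ_i=s_i^*\sZ$, mapped to~$X$ by~$f_i$. Let $\sJ=C\times T$, mapped to~$X$ by $f_1|_C=f_2|_C$. Glue $\sZ_2$ to~$\sJ$ along $C\times T_1$, and $\sZ_1$ to~$\sJ$ along $C\times T_2$. The resulting scheme $\sY$ is projective over~$T$, since ample line bundles on the pieces can be chosen to agree on~$C$. Embed it in $X\times\P^N\times T$ with $N$ large, and blow up~$\sJ$ in this ambient space. Let $\mathbf E$ be the exceptional divisor and $\sZ_i'$ the strict transform of~$\sZ_i$. We claim that the $\sZ_i'$ are flat over~$T$ with nodal fibres, and that on the blow-up
\begin{equation}\label{eq:ideal}
\sI_\sY\cdot\sO=\sI_{\sZ_1'\sqcup\sZ_2'}(-\mathbf E).
\end{equation}

It suffices to check this above $C\times T_1$. Write $s_2=\varepsilon\tau$, where $\tau$ is a local equation of~$T_1$. At a node of~$\sZ_0$, there are \'etale coordinates $v,w_1,\dots,w_n$ on the ambient space, relative to~$T$, in which
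\[
\sJ=\{w_1=\dots=w_n=0\},\qquad \sZ_2=\{w_1=\tau,\ vw_2=\varepsilon\tau,\ w_3=\dots=w_n=0\}.
\]
The ideal of~$\sY$ contains $w_1(w_1-\tau)$, $w_2(w_1-\tau)$, $vw_2-\varepsilon w_1$ and $w_3,\dots,w_n$. Divide these by the equation of~$\mathbf E$. In the chart where this equation is~$w_1$, they define the nodal family $v\cdot(w_2/w_1)=\varepsilon$. In the chart where it is~$w_2$, they define the nodal family $w_2\cdot(w_1/w_2)=\tau$. In the other charts they generate the unit ideal. At a smooth point of~$\sZ_0$, we can take $\sZ_2=\{w_1=\tau,\ w_2=\dots=w_n=0\}$, and the verification is immediate. The claim follows.

By~\eqref{eq:ideal} and Bertini's theorem, $n-1$ general sections of $\sI_\sY(m)$, for $m$ large, cut out a smooth family of surfaces $\sW\to T$ in the blow-up, containing $\sZ_1'$ and~$\sZ_2'$. Moreover $\sJ'=\mathbf E\cap\sW$ is a relative Cartier divisor. The fibres of $\mathbf E\to\sJ$ are projective spaces of dimension $n-1$, on which our $n-1$ equations are linear. Above the generic point of~$C$, the base locus of these linear forms is empty or a single reduced point, by~\eqref{eq:ideal}, so the general equations are independent there. Hence each fibre of~$\sJ'$ maps to~$C$ isomorphically above the generic point of~$C$. We set
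\[
\omega=[\sO_{\sZ_1'}]+[\sO_{\sZ_2'}]-[\sO_{\sJ'}]\in K_0(\sW).
\]

\step{Step 3. Three twisted classes.}
Let $\sH_1$, $\sH_2$ and $\sH_\sJ$ be the pull-backs of~$\sH$ along $\sZ_1'\to s_1^*\sC$, $\sZ_2'\to s_2^*\sC$ and $\sJ'\to C$. We view them as sheaves on~$\sW$, flat over~$T$. Over~$T_0$, the three conics are equal to~$C$. Therefore
\[
\kappa_0=[\sH_1]+[\sH_2]-[\sH_\sJ]
\]
is a twisted class over~$T_0$, for the algebra of~$C$.

Let $K=L(T_1)$. Over~$K$, both $\sZ_2'$ and $\sJ'$ map to~$C$, so we may view them as subschemes of $C\times\sW_K$. They coincide above the generic point of~$C_K$, because the component of $\sZ'_{2,K}$ that dominates~$C_K$ lies in $\mathbf E\cap\sW$. By localisation and d\'evissage, there are closed points $c_1,\dots,c_l$ of~$C_K$, with residue fields $E_1,\dots,E_l$, and classes $\lambda_j\in K_0(\sW_{E_j})$, such that
\begin{equation}\label{eq:residual}
[\sO_{\sZ_2'}]-[\sO_{\sJ'}]=\sum_j (c_j)_*\lambda_j\quad\text{in }K_0(C\times\sW_K).
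\end{equation}

Let $Q_1$ be the generic fibre of $s_1^*\sC$ over~$T_1$. Let $U_1$ be a smooth integral variety, projective over~$T_1$, with generic fibre $\prod_j R_{E_j/K}(Q_{1,E_j})$. It is a tower over~$L$. Let $p_j$ denote the tautological points of~$Q_1$. Over the generic fibre of $U_1\to T_1$, set
\[
\kappa_1=[\sH_1]+\sum_j N_{E_j/K}\bigl(p_j^*\sH\otimes\lambda_j\bigr),
\]
where $N$ stands for push-forward. This is a class of modules over the algebra of $s_1^*\sC$. Extend it in any way over~$U_1$.

At a point of the generic fibre where the algebra splits, the second term of~$\kappa_1$ corresponds to $[\sO_{\sZ_2'}]-[\sO_{\sJ'}]$, by~\eqref{eq:residual}. Thus $\kappa_1-\omega$ is the class of a rational point of the conic~$\sZ_1'$. It follows that $\kappa_1$ is a twisted class over~$U_1$, and that the associated family $r$ is constant, equal to~$z_1$.

The completion of~$K$ at~$x_1$ is $L((s_1))$. Over $L[[s_1]]$, choose an isomorphism between $s_1^*\sC$ and the constant conic~$C$ that is the identity on the closed fibre. The points $c_j$ then define an $L((s_1))$-point of~$U_1$. By~\eqref{eq:residual} and the projection formula, $\kappa_1$ equals $[\sH_1]+[\sH_2]-[\sH_\sJ]$ at this point. By properness, this point specialises to some $u_1\in U_1(L)$ above~$x_1$. Specialising the equality gives
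\[
\kappa_1(u_1)=\kappa_0(x_1).
\]
As $C'$ has a rational point, Hensel's lemma and properness also give a point $u_1'\in U_1(L)$ above~$y_1$. At~$u_1'$, the algebra is split and $r$ takes the value~$z_1$.

Exchanging the indices $1$ and~$2$, we obtain $U_2$, $\kappa_2$, $u_2$ and~$u_2'$.

\step{Step 4. Conclusion.}
Apply Proposition~\ref{prop:moduli} to the three towers $T_0,U_1,U_2$, with marked points $x_i,u_i,u_i'$. As $\psi_i(u_i)=\psi_0(x_i)$ for $i\in\{1,2\}$, the class
\[
[m_{u_1'}]-[m_{u_2'}]=\bigl(\psi_1(u_1')-\psi_1(u_1)\bigr)+\bigl(\psi_0(x_1)-\psi_0(x_2)\bigr)+\bigl(\psi_2(u_2)-\psi_2(u_2')\bigr)
\]
is accessible in $\CH(\overline M)$. The two points $m_{u_i'}$ lift to rational points of~$P$. By Proposition~\ref{prop:lifting}, the difference of the lifts is accessible. Its image by~$r$ is $z_1-z_2$.
\end{proof}

\subsection{Removing a conic bundle}

The next proposition shortens the base of a family, at the cost of changing the variety in which it takes its values.

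\begin{prop}\label{prop:remove}
Let $\rho:Z\to Z'$ be a smooth conic bundle over a smooth integral variety. Let $\Gamma$ be a family on~$Z$, with values in~$X$, that vanishes at finitely many given points $v_i\in Z(F_i)$. There is a family $\Gamma'$ on~$Z'$, with values in some smooth projective variety, such that:
\begin{enumerate}
\item $\Gamma'(\rho(v_i))=0$ for all~$i$;
\item for every zero-cycle $y$ on~$Z$, if $\Gamma'(\rho_*y)$ is accessible, then so is $\Gamma(y)$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $X$ is connected, that $\Gamma$ has integral coefficients and that $\Gamma(v_i)=0$ in $\CH_0(X_{F_i})$. Over a dense open subset $Z''\subset Z'$, there is a smooth projective relative curve $D=D^+\sqcup D^-$, with a finite morphism $\xi:D\to\rho^{-1}(Z'')$ and a morphism to~$X$, such that $\Gamma=D^+-D^-$. On a fibre where the conic is split, we write $\xi^*\sO(\pm1)$ for the line bundle equal to $\xi^*\sO(1)$ on~$D^+$ and to $\xi^*\sO(-1)$ on~$D^-$.

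\step{Step 1. The limits of~$D$.}
For each~$i$, choose an arc $\Spec F_i[[t]]\to Z'$ centred at $\rho(v_i)$, with generic point in~$Z''$. After extracting a root of~$t$, the curve $D$ extends over this arc as a stable map to $Z\times X$ (see~\cite[\S4.2]{fp}). Let $D_i$ be the closed fibre. Represent $\xi^*\sO(\pm1)$ on~$D_i$ by $\delta_i^+-\delta_i^-$, where $\delta_i^+,\delta_i^-$ are disjoint reduced divisors in the smooth locus. By specialisation, the class of this divisor in $\CH_0(X_{F_i})$ is $\Gamma(v_i)=0$.

By Lemma~\ref{lem:config}, there is a smooth projective curve mapping to~$X$ on which two disjoint reduced divisors $\delta_i^+\sqcup R_i$ and $\delta_i^-\sqcup R_i$ are linearly equivalent. Glue it to~$D_i$ along $\delta_i^\pm$, and identify the two copies of~$R_i$. We obtain a nodal curve $\widetilde D_i\supset D_i$, mapping to~$X$, such that $\delta_i^+-\delta_i^-$ vanishes in $\CH_0(\widetilde D_i)$.

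Let $\sL$ be a large power of the tensor product of the dualising sheaf with the cube of a fixed very ample line bundle on $Z\times X$. It is defined on~$D$ and on its stable extensions. We may assume that $\sL$ is relatively very ample, has no $H^1$ on the fibres, and that $\sL|_{D_i}$ extends to a very ample line bundle on~$\widetilde D_i$. Embed each $\widetilde D_i$ in $\P^N$ by sections of such an extension, with the same~$N$ for all~$i$.

\step{Step 2. A family of surfaces.}
Let $T^0\to Z''$ parametrise the $(N+1)$-tuples of sections of~$\sL$ that embed a fibre of~$D$ in~$\P^N$. This is an open subset of a vector bundle. It maps to the relative Hilbert scheme of $Z\times X\times\P^N$ over~$Z'$. Choose a smooth variety $T^1\supset T^0$, projective over~$Z'$ and birational to~$T^0$, to which this morphism extends. The sections that embed $D_i$ lift over the $i$th arc. By properness, the arc lifts to~$T^1$, and the Hilbert point of its centre is~$D_i$. Near these centres, $D$ therefore extends to a family of nodal curves $\sD=\sD^+\sqcup\sD^-$, embedded in $X\times\P^N$ and equipped with a morphism $\xi$ to the conic bundle.

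For $m$ large, the tuples of $\dim(X)+N-2$ equations of degree~$m$ that vanish on a fibre of~$\sD$ form a vector bundle over this neighbourhood. Let $T$ be the open subset of tuples that cut out a smooth surface, and $\sW\to T$ the resulting family. By Bertini's theorem, there is $t_i\in T(F_i)$ above the $i$th centre such that $\sW_{t_i}\supset\widetilde D_i$. The extension $L(T)/L(Z')$ is purely transcendental.

\step{Step 3. Two twisted classes.}
Set $\omega=[\sO_\sD]$. Consider the following two twisted classes over~$T$. The first one is
\[
\kappa_1=[\xi^*\sH|_{\sD^+}]+[\xi^*(\sH\otimes\Omega^1_{Z/Z'})|_{\sD^-}],
\]
for the algebra of~$\rho$. Where the conic splits, it corresponds to $[\xi^*\sO(\pm1)]$. The second one, $\kappa_2$, is the class that corresponds to~$\omega$ for the split algebra. At~$t_i$, the conic is split by~$v_i$ and $\delta_i^+-\delta_i^-$ is rationally trivial on~$\sW_{t_i}$. Hence the two twisted classes are isomorphic at~$t_i$.

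Apply Proposition~\ref{prop:moduli} to two copies of~$T$, with the $t_i$ marked on both. The family $\psi_1-\psi_2$ comes from a family $\Gamma'$ on~$Z'$, with values in~$\overline M$, which satisfies~(1).

The function field of $Z\times_{Z'}T$ splits both algebras, so over it $\psi_1$ and $\psi_2$ lift to points of~$P$. This field is purely transcendental over $L(Z)$. The difference of the two lifts is therefore a family $\widetilde\Gamma$ on~$Z$, with values in~$P$. By construction,
\[
\pi_*\widetilde\Gamma=\rho^*\Gamma'\qquad\text{and}\qquad r(\widetilde\Gamma)=\Gamma.
\]
If $\Gamma'(\rho_*y)$ is accessible, then so is $\widetilde\Gamma(y)$, by Proposition~\ref{prop:lifting}, and hence so is $\Gamma(y)$.
\end{proof}

To apply this to towers, we must pass from Weil restrictions of conics to conics.

\begin{lem}\label{lem:iterated}
Let $E$ be a finite \'etale algebra over a field~$K$ and let $Q$ be a conic over~$E$. After a finite extension of~$K$ of odd degree, the product of $R_{E/K}Q$ with some affine space is birational to an iterated conic bundle.
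\end{lem}

\begin{proof}
Consider the class of varieties that are stably birational to an iterated conic bundle. If the base and the generic fibre of a fibration belong to it, so does the total space. After an extension of odd degree, each factor of~$E$ is obtained by successive quadratic extensions. It thus suffices to show that the class is stable under Weil restriction along a quadratic extension. Working one stage at a time, we are reduced to $V=R_{E/K}Q$ with $E/K$ quadratic.

In the quaternion algebra of~$Q$, the pure quaternions $x$ with $x^2\in K$ form the cone over a smooth quadric $V'\subset\P^5_K$. This quadric is birational to a conic bundle over~$\P^3_K$. It has a point over $K(V)$, since a split algebra contains nonzero nilpotent elements. Hence $V\times V'$ is stably birational to~$V$. Over $K'=K(V')$, the algebra can be written $(a,b)$ with $a\in K'^*$. So $V_{K'}$ is birational to a torsor under the Weil restriction, from $E\otimes_KK'$ to~$K'$, of the torus $u^2-av^2=1$. That Weil restriction is an extension of two tori of dimension~$1$, and a torsor under a torus of dimension~$1$ is an open subset of a conic. Hence $V\times V'$ is birational to an iterated conic bundle.
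\end{proof}

\subsection{Proof of the descent theorem}

\begin{prop}\label{prop:induction}
Let $F$ be a $2$-special closure of~$L(C)$. Let $\Gamma$ be a family on a projective tower $Y$ over~$L$, with values in any smooth projective variety. If $\Gamma(w)=0$ for some $w\in Y(F)$, then $\Gamma(w_0)$ is accessible for every $w_0\in Y(L)$.
\end{prop}

\begin{proof}
We argue by induction on the length of~$Y$. In length~$0$, the class $\Gamma$ vanishes over~$F$, hence over $L(C)$, and Proposition~\ref{prop:killed} applies.

Otherwise, let $Y\dashrightarrow Y'$ be the last stage of the tower, with $Y'$ projective. By Lemma~\ref{lem:iterated}, after replacing $Y$ with $Y\times\P^m$, we can find a morphism $\rho:U\to U'$ between dense open subsets of $Y$ and~$Y'$, a connected finite \'etale cover $Z_0\to U'$ of odd degree~$d$, and a factorisation
\[
U\times_{U'}Z_0=Z_l\longrightarrow Z_{l-1}\longrightarrow\cdots\longrightarrow Z_0
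\]
in which each $Z_j$ is a dense open subset of a smooth conic bundle over~$Z_{j-1}$. By Koll\'ar's theorem over $L$ and over~$F$, we may assume that $w_0$ and $w$ lie in~$U$.

Let $\Gamma_l$ be the pull-back of~$\Gamma$ to~$Z_l$. It vanishes at all the points above~$w$. Applying Proposition~\ref{prop:remove} $l$ times, we obtain a family $\Gamma_0$ on~$Z_0$ that vanishes at all the points above $\rho(w)$. Its norm $\Gamma'$ is a family on~$Y'$ with $\Gamma'(\rho(w))=0$. By induction, $\Gamma'(\rho(w_0))$ is accessible.

Let $y$ be the fibre of $Z_l\to U$ above~$w_0$, viewed as a zero-cycle. The value of~$\Gamma_0$ at the push-forward of~$y$ is $\Gamma'(\rho(w_0))$. By property~(2) of Proposition~\ref{prop:remove}, used $l$ times, $\Gamma_l(y)=d\,\Gamma(w_0)$ is accessible. As $d$ is odd, so is $\Gamma(w_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:descent}]
Lemma~\ref{lem:weil}, applied to $K=L(C)$, gives a projective tower $Y$ over~$L$, a family~$\Gamma$, and points $w_0\in Y(L)$, $w\in Y(L(C))$ with $\Gamma(w_0)=0$ and $\Gamma(w)=z$. The family $z-\Gamma$ vanishes at~$w$. By Proposition~\ref{prop:induction}, its value $z$ at~$w_0$ is accessible.
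\end{proof}

\begin{cor}\label{cor:cd1}
Let $X$ be a smooth projective variety over a field~$L$. If $z\in\CH(X)$ vanishes over every extension of~$L$ of cohomological dimension at most~$1$, then $z$ is accessible.
\end{cor}

\begin{proof}
Suppose that $z$ is not accessible. By Lemma~\ref{lem:formal} and Theorem~\ref{th:descent}, this persists after passing to a $2$-special closure, to the function field of a conic, or to a filtered union of fields over which it holds. Repeating these operations, we reach a $2$-special field $F$ over which every conic has a point and $z$ is still not accessible. By Merkurjev's theorem~\cite{merkurjev81}, the $2$-torsion of $\Br(F)$ is generated by quaternion algebras, so $H^2(F,\Z/2\Z)=0$. The absolute Galois group of~$F$ is a pro-$2$-group, hence $\operatorname{cd}(F)\leq1$. Thus $z_F=0$, a contradiction.
\end{proof}

\section{Applications}\label{sec:applications}

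From now on, $k$ is a number field.

\subsection{The arithmetic of towers}

For a smooth projective variety $Y$ over~$k$, let $\CH_{0,\A}(Y)$ be the product of the groups $\CH_0(Y_{k_v})$, taken modulo norms from $\bar k_v$ when $v$ is infinite. Write $\widehat G=\varprojlim G/nG$ for an abelian group~$G$. One says that $Y$ satisfies~(E) if the complex
\[
\widehat{\CH_0(Y)}\longrightarrow\widehat{\CH_{0,\A}(Y)}\longrightarrow\Hom(\Br(Y),\Q/\Z)
\]
is exact. This is a birational invariant. Let us say that $Y$ satisfies $(\mathrm E')$ if the image of the first map contains the image of $Y(\A_k)^{\Br(Y)}$.

We use the following theorem of Harpaz and Wittenberg \cite[Theorem~8.3 and Corollary~8.4]{hw}. \emph{Let $Y$ be smooth, projective and irreducible, and let $Y\to\P^n_k$, $n\geq1$, be a dominant morphism with rationally connected geometric generic fibre. If the fibres above the closed points of a dense open subset satisfy $(\mathrm E')$, then $Y$ satisfies~$(\mathrm E)$.} The condition on components of multiplicity~$1$ that appears in \emph{loc.\ cit.}\ holds here by~\cite{ghs}.

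\begin{lem}\label{lem:towersE}
A projective tower $Y$ over a number field with $Y(\A_k)\neq\varnothing$ satisfies~$(\mathrm E)$.
\end{lem}

\begin{proof}
We use induction on the dimension, over all number fields at once. The case of a point is standard. Otherwise, the first nontrivial stage $R_{E/k}Q$ of the tower has points everywhere locally. By the Hasse principle for conics, it is rational. After a birational modification, $Y$ therefore maps to some $\P^n_k$ with $n\geq1$, and the fibres above a dense open subset are towers of smaller dimension. These fibres satisfy $(\mathrm E')$, by induction if they have an adelic point and trivially otherwise. The theorem of Harpaz and Wittenberg applies.
\end{proof}

\subsection{Proofs of the main theorems}

Let $X$ be a smooth, projective, rationally connected variety over~$k$. By the decomposition of the diagonal, there is an integer $e\geq1$ that kills $A_0(X_F)$ for every extension $F/k$. The group $A_0(X_F)$ vanishes if $F$ is algebraically closed, and $A_0(X_{k_v})=0$ for almost all~$v$, by~\cite{ks}.

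\begin{prop}\label{prop:arith}
Assume that $X$ satisfies~$(*)$. Let $V$ be a smooth, projective, geometrically integral variety over~$k$ and let $\Theta\in A_0(X_{k(V)})$. Let $(y_v)$ be a collection of local zero-cycles on~$V$ that is orthogonal to $\Br(V)$. Then an odd multiple of $(\Theta(y_v))_v$ comes from $A_0(X)$.
\end{prop}

\begin{proof}
By Corollary~\ref{cor:cd1}, the class $\Theta$ is accessible over $k(V)$. Apply Lemma~\ref{lem:weil} and clear denominators. We obtain a projective tower $Y$ over~$k$ with a rational point, a rational map $w:V\dashrightarrow Y$, a class $\Gamma\in A_0(X_{k(Y)})$ and an odd integer~$d$ such that $\Gamma\circ w=d\,\Theta$ as correspondences.

The collection $(w(y_v))$ is orthogonal to $\Br(Y)$, by functoriality and birational invariance. By Lemma~\ref{lem:towersE}, there is $y\in\CH_0(Y)$ that agrees with $w(y_v)$ modulo~$e$ at the finite places, and modulo~$e$ and norms at the infinite places. As $\Gamma$ takes its values in~$A_0$, it kills both multiples of~$e$ and norms from~$\bar k_v$. Hence $\Gamma(y)\in A_0(X)$ restricts to $d\,\Theta(y_v)$ for every~$v$.
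\end{proof}

Let now $(z_v)\in\bigoplus_vA_0(X_{k_v})$ be orthogonal to $\Br(X)$. In each of the two theorems, we must show that an odd multiple of $(z_v)$ comes from $A_0(X)$.

\begin{proof}[Proof of Theorem~\ref{th:general}]
Let $h$ be a zero-cycle of odd degree on~$X$ and let $\eta$ be the generic point. Apply Proposition~\ref{prop:arith} with $V=X$, $\Theta=\deg(h)\eta-h$ and $y_v=z_v$. Then $\Theta(y_v)=\deg(h)z_v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:surfaces}]
By \cite[Theorem~A]{ct83}, the group $A_0$ of a geometrically rational surface vanishes over any field of cohomological dimension at most~$1$. Thus $(*)$ holds.

Fix a closed point $x\in X$. For each~$v$ with $z_v\neq0$, choose a smooth, geometrically connected curve in~$X_{k_v}$ through $x$ and the support of a representative of~$z_v$. By the Riemann--Roch theorem, $z_v+mx$ is rationally equivalent to a reduced effective cycle $x_v$ for all large~$m$. Likewise $mx$ is rationally equivalent, over~$k$, to a reduced effective cycle~$o$. Set $x_v=o$ at the other places. Let $V$ be the Hilbert scheme of $m\deg(x)$ points on~$X$. It is smooth, projective and geometrically rational. We have $o\in V(k)$ and $x_v\in V(k_v)$. Let $\Theta$ be the universal cycle minus~$mx$, and set $y_v=[x_v]-[o]$. Then $\Theta(y_v)=z_v$.

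It remains to see that $(y_v)$ is orthogonal to $\Br(V)$. Pulling back to the universal subscheme, which is finite and flat over~$V$, and taking norms, we obtain compatible maps $\nu:\Br(X)\to\Br(V)$ and $\Pic(X_{\bar k})\to\Pic(V_{\bar k})$. By Fogarty's theorem~\cite{fogarty}, the second one identifies the Galois module $\Pic(V_{\bar k})$ with $\Pic(X_{\bar k})\oplus\Z$. It therefore induces an isomorphism on $H^1(k,-)$. Over a number field, these two cohomology groups are the Brauer groups of $X$ and~$V$ modulo constants. Hence $\Br(V)$ is generated by constant classes and by the image of~$\nu$. Constant classes vanish on~$y_v$, which has degree~$0$, and $\nu(\alpha)(y_v)=\alpha(z_v)$ for $\alpha\in\Br(X)$. We conclude by Proposition~\ref{prop:arith}.
\end{proof}

\subsection{Cases of the full conjecture}

\begin{cor}\label{cor:full}
Let $X$ be a smooth, projective, geometrically rational surface over~$k$. Assume that at every finite place of bad reduction, the decomposition group acts on $\Pic(X_{\bar k})$ through a $2$-group. Then Conjecture~\ref{conj} holds for~$X$. In particular, it holds for the del Pezzo surface $w^2=ax^4+by^4+cz^4$, for all $a,b,c\in k^*$.
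\end{cor}

\begin{proof}
By~\cite{ct83}, the group $A_0(X_{k_v})$ vanishes at the places of good reduction, and it always embeds in $H^1(k_v,S)$, where $S$ is the torus with character group $\Pic(X_{\bar k})$. The latter group is killed by the degree of any splitting field of~$S_{k_v}$. The middle term of~\eqref{eq:complex} is thus a $2$-group, and Theorem~\ref{th:surfaces} gives exactness. The exceptional curves of the diagonal surface are defined over $k(\zeta_8,a^{1/4},b^{1/4},c^{1/4})$ (see~\cite{krt}), a Galois extension whose degree is a power of~$2$.
\end{proof}

\subsection{The odd primes}

At an odd prime~$p$, conics would have to be replaced with Severi--Brauer varieties of dimension $p-1$. The proofs in~\S\ref{sec:descent} use the fact that a family of zero-cycles on a conic is carried by a curve. This curve can be placed on a surface, where obstructions to deforming sheaves can be killed. We do not know a substitute for this step in higher dimension, and the odd part of Conjecture~\ref{conj} is not addressed by our method.

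\end{document}
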